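# Periodic KPP equations: chaotic advection, residual diffusivity, and the square-root law for spreading speeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spreading speeds of a periodic Fisher-KPP equation with an incompressible advection term of large amplitude $A$. We assume that a set of positive measure of trajectories is chaotic and disperses, however slowly. We first prove that the spreading speeds then grow at least like $\sqrt A$, and that the effective diffusivity stays away from zero as the molecular diffusivity vanishes. No ergodicity, mixing rate or uniform hyperbolicity is required. The result covers time-periodic flows in any dimension and steady three-dimensional flows without stagnation points. For the latter, it extends to ignition reactions. Lastly, we show that both bounds are optimal, by constructing a smooth time-periodic flow in $\mathbb R^3$ with a speed of exact order $\sqrt A$ and an effective diffusivity that stays between two positive constants.

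**Keywords:** KPP equation; advection term; principal eigenvalue; spreading speeds; residual diffusivity; Lyapunov exponents.

**MSC 2020:** 35K57, 35B27, 37D25, 76R50.

## 1 Introduction

This article is about a species that invades a periodic environment while being stirred by a strong incompressible flow. It is guided by two questions.

1. If the trajectories of the flow are chaotic, how fast do the spreading speeds grow with its amplitude?
2. Does such a flow still disperse individuals diffusively when their own diffusivity tends to zero?

The model is
$$\partial_tu=\Delta u-A\,b(At,x)\cdot\nabla u+f(x,u),\qquad t>0,\ x\in\mathbb R^N. \tag{1}$$
Increasing $A$ makes the same trajectories run faster.

In dimension one, Boutillon, Hamel and Roques [11] compared the spreading speeds with the principal eigenvalue $k_0$ that measures the ability of persistence. Without advection, the speeds are at most $2\sqrt{k_0}$. With advection, neither quantity controls the other, and reversing the advection may change both. In higher dimension, a chaotic incompressible flow is expected to restore a relationship between them. It should act as an eddy diffusivity of order $A$, and hence give speeds of order $\sqrt{Ak_0}$. This square-root law goes back to Damköhler [16]. Our purpose is to prove it as a general lower bound, and to show that this bound is attained.

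### Main assumptions

We fix a unit vector $e\in\mathbb R^N$. The field $b$ is of class $\mathcal C^\infty$, divergence-free and $\mathbb Z^N$-periodic in $x$, and $w:=e\cdot b$ has zero mean over the period cell in $(t,x)$. It depends on $x$ only through $x_1,\dots,x_n$ for some $n\le N$, the main case being $n=N$. We consider two situations.

- **(a)** The field $b$ is $1$-periodic in time. We set $M=\mathbb T^n\times\mathbb T$ and $B=(b_1,\dots,b_n,1)$.
- **(b)** The field $b$ is steady, $n=3$, and $B=(b_1,b_2,b_3)$ does not vanish on $M=\mathbb T^3$.

In both cases the flow $\varphi_t$ of $B$ preserves the Lebesgue measure $|\cdot|$ on $M$. The displacement in the direction $e$ is
$$S_t(p):=\int_0^tw(\varphi_s(p))\,ds .$$
The *chaotic region* $\mathcal H\subset M$ is the set of Lyapunov regular points at which all exponents are nonzero, except that of the direction $B$. When $\dim M=3$, this just means that one exponent is positive. We say that $b$ *disperses chaotically in the direction $e$* if
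$$\lim_{R\to+\infty}\ \sup_{t>0}\ \big|\{p\in\mathcal H:\ |S_t(p)|>R\}\big|>0. \tag{2}$$
No rate of dispersion is prescribed, and nothing is assumed outside $\mathcal H$.

Except in Theorem 2.2, the reaction is of KPP type, as in [11]. It is periodic in $x$, the functions $f$ and $\partial_uf$ are locally Hölder continuous, $f(x,0)=0$, the ratio $f(x,u)/u$ decreases in $u>0$, and $f\le0$ for large $u$. We set $r=\partial_uf(\cdot,0)$ and assume that its mean $\overline r$ is positive. The function $r$ may change sign.

### Characterization of persistence, spreading and effective diffusion

Put $s=At$. Let $k_\lambda$ be the principal eigenvalue of
$$\psi\mapsto A\partial_s\psi+\Delta\psi+(Ab+2\lambda e)\cdot\nabla\psi+(\lambda^2+\lambda Aw+r)\psi \tag{3}$$
on periodic functions. In case (b), the variable $s$ is absent. Dividing the eigenvalue equation by $\psi$ and integrating gives $k_0\ge\overline r>0$, so the population persists. Its spreading speed in the direction $e$ is
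$$c_e[r;Ab]=\inf_{\lambda>0}\frac{k_\lambda}{\lambda}, \tag{4}$$
see [7, 31]. This is the speed of front-like solutions. It is also the support function of the spreading set of compactly supported solutions.

For $\kappa>0$, let $L_\kappa=\partial_s+b\cdot\nabla+\kappa\Delta$, and let $v_\kappa$ be a periodic solution of $w+L_\kappa v_\kappa=0$. The *effective diffusivity* in the direction $e$ is
$$D_\kappa:=\kappa\int|e+\nabla v_\kappa|^2=\kappa\big(1+\|\nabla v_\kappa\|_2^2\big).$$
One speaks of *residual diffusivity* when $D_\kappa$ does not vanish in the limit $\kappa\to0$.

The known growth rates for periodic flows come from ordered structures. For steady flows, the speed is of order $A$ if and only if there is a suitable first integral in $H^1$ [8, 33]. For steady planar cellular flows, $D_\kappa$ is of order $\sqrt\kappa$ [18] and the speed is of order $A^{1/4}$ [1, 25]. The speed is comparable to $\sqrt{AD_{1/A}}$ for steady planar flows, but not in general in dimension three [27, 34].

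For chaotic flows, residual diffusivity and sublinear speed-up have been observed numerically [10, 23, 24]. Residual diffusivity has been proved in discrete time for noisy expanding Bernoulli maps [15, 19]. The effect of a small diffusion is also understood for Anosov flows [17], but $\mathbb T^3$ carries no such flow. To our knowledge, neither question above had been answered for smooth chaotic periodic flows in Euclidean space.

## 2 Main results

Section 2.1 contains the lower bounds. Section 2.2 deals with their optimality and with examples.

### 2.1 The influence of a chaotic advection

**Theorem 2.1.** *Assume (a) or (b), and let $b$ disperse chaotically in the direction $e$. There is $D_*>0$, depending only on $b$ and $e$, such that:*

*(i) $D_\kappa\ge D_*$ for all small $\kappa>0$;*

*(ii) for every growth rate $r$ with $\overline r>0$,*
$$\liminf_{A\to+\infty}\frac{c_e[r;Ab]}{\sqrt A}\ \ge\ 2\sqrt{D_*\,\overline r}.$$

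When $r$ is constant, $\overline r=k_0$, and item (ii) is the lower half of the square-root law. Condition (2) is unchanged when $e$ is replaced by $-e$, or $b$ by the reversed flow $-b(-t,x)$. The lower bound therefore holds for both orientations of the advection, and in both directions $\pm e$.

The mechanism does not depend on the linear formula (4). A *pulsating front* with speed $c>0$ is a solution $0<u<1$ defined for all times, such that $u(t+e\cdot l/c,x+l)=u(t,x)$ for $l\in\mathbb Z^N$, and $u\to0$ as $t\to-\infty$ and $u\to1$ as $t\to+\infty$, locally uniformly. We refer to [6] for existence.

**Theorem 2.2.** *Assume (b) with $N=3$, and (2). Let $f=f(u)$ be Lipschitz continuous and nonnegative on $[0,1]$, with $f(0)=f(1)=0$ and $f\not\equiv0$. There is $C>0$ such that, for large $A$, every pulsating front of (1) in the direction $e$ has a speed $c\ge\sqrt A/C$.*

### 2.2 Optimality and examples

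No matching upper bound holds in general, since a chaotic region may coexist with channels that make the speed linear in $A$. The next result shows that Theorem 2.1 cannot be improved.

**Theorem 2.3.** *Let $N=3$ and $e=(0,0,1)$. There are a smooth time-periodic flow satisfying the assumptions of Theorem 2.1 and a constant $C$ such that, for small $\kappa$, and for each $r$ with $\overline r>0$ and all large $A$,*
$$\frac1C\le D_\kappa\le C\qquad\text{and}\qquad\frac1C\sqrt{A\,\overline r}\ \le\ c_e[r;Ab]\ \le\ C\sqrt{A\max r}.$$

Theorem 2.1 also applies to planar flows without ballistic transport.

**Proposition 2.4.** *There is a smooth time-periodic planar flow $b$ with zero mean such that, in every direction, (2) holds and $S_t/t\to0$ almost everywhere.*

With this $b$, the steady field $(b(x_3,x_1,x_2),1)$ satisfies (b) and (2) for every horizontal $e$.

We do not prove that $D_\kappa$ or $c_e/\sqrt A$ converges. We also recall that, for classical examples such as the ABC flows, it is not known whether $|\mathcal H|>0$.

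The idea of the proof is as follows. If $D_\kappa$ or $c_e/\sqrt A$ is small, then some function $e\cdot x+v$, with $v$ periodic, varies by much less than $\sqrt T$ along noisy trajectories of duration $T\asymp\ln(1/\kappa)$. This duration is enough to stretch discs far below the diffusive scale to a fixed size. A quantitative version of Hopf's argument then shows that $v$ varies by much less than $\sqrt T$ on a fixed fraction of $\mathcal H$. This is impossible, because chaotic trajectories travel a distance at least of order $\sqrt T$.

**Outline of the paper.** Section 3 proves this last fact. Section 4 contains the Hopf argument with noise, which is the main step. Theorems 2.1 and 2.2 are deduced in Section 5. Theorem 2.3 is proved in Section 6, and Proposition 2.4 in Appendix A. Constants denoted by $C$ never depend on $\kappa$, $A$ or $v$.

## 3 Chaotic trajectories spread at least diffusively

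By Pesin's theorem [2, 26], $\mathcal H$ is, up to a null set, a countable union of ergodic components of positive measure. By (2), the family $(S_t)_{t>0}$ is not tight on one of them. We call this component $E$ and keep it throughout Sections 3 and 4.

We use the following known description of $E$. A function on a space of two-sided sequences is called Hölder if it is bounded and if its oscillation among sequences that agree on $[-j,j]$ decays exponentially in $j$.

**Theorem 3.1 (symbolic coding).** *There are an irreducible two-sided Markov shift $(\Sigma,\sigma)$ on a countable alphabet, Hölder maps $\pi:\Sigma\to M$ and $\tau:\Sigma\to\mathbb R$ with $\inf\tau>0$ and $\pi(\sigma\omega)=\varphi_{\tau(\omega)}(\pi\omega)$, and an ergodic invariant probability $\nu$ charging all cylinders, such that:*

*(i) Lebesgue measure on $E$ is a multiple of the image of $\nu\otimes ds$, restricted to $\{0\le s<\tau(\omega)\}$, under $(\omega,s)\mapsto\varphi_s(\pi\omega)$;*

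*(ii) the conditional probability of $\omega_0$ given $\omega_1,\omega_2,\dots$ has a version $g>0$ such that, for some $\theta\in(0,1)$, $|\ln g(\omega)-\ln g(\omega')|\le C\theta^j$ whenever $\omega,\omega'$ agree on $[0,j]$ and $j\ge1$.*

The coding is due to Sarig [28] and Ben Ovadia [3] in case (a), and to Lima and Sarig [22] in case (b). By Pesin's formula and Ruelle's inequality, the normalized volume on $E$ is an equilibrium state of the geometric potential, which is Hölder on $\Sigma$. Item (ii) is the resulting Gibbs property [14]; see [4, 29] for case (a) and [21] for case (b). This theorem is the reason for the restrictions in (b).

**Lemma 3.2.** *We have*
$$\lim_{\varepsilon\to0}\ \limsup_{m\to+\infty}\ \frac1m\int_0^m\big|\{p\in E:\ |S_t(p)|\le\varepsilon\sqrt m\}\big|\,dt=0 .$$

*Proof.* If $\int_Ew\ne0$, this follows from the ergodic theorem. Assume that $\int_Ew=0$. The function $a(\omega)=S_{\tau(\omega)}(\pi\omega)$ is Hölder and has zero mean. Write $a_j=\sum_{0\le i<j}a\circ\sigma^i$. There is $C_0$ such that $|a_j(\omega)-a_j(\omega')|\le C_0$ whenever $\omega,\omega'$ agree on $[0,j]$.

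Fix a symbol $o$. A *loop* of length $\ell$ is an admissible word $\alpha=\alpha_0\cdots\alpha_\ell$ with $\alpha_0=\alpha_\ell=o$. We denote by $a(\alpha)$ the value of $a_\ell$ at the associated periodic sequence.

Suppose that $a(\alpha)/\ell$ has the same value $\bar a$ for all loops. Then $|a_j-j\bar a|\le C_0$ whenever $\omega_0=\omega_j=o$, and $\bar a=0$ by the ergodic theorem. Hence $|S_t|\le C_0+\|w\|_\infty(t^++t^-)$, where $t^+$ is the waiting time after $0$ until the next visit to $o$, and $t^-$ is the time elapsed at $t$ since the last visit. The laws of $t^\pm$ do not depend on $t$. Thus $(S_t)$ is tight on $E$, a contradiction.

By repeating two loops with different averages, we get loops $\alpha,\beta$ of the same length $\ell$ with $a(\beta)-a(\alpha)\ge4C_0+1$. We now exchange these words, in the spirit of Kesten's pattern argument [20]. Let $U:[\beta]\to[\alpha]$ be the map between cylinders that replaces $\beta$ by $\alpha$ in positions $0,\dots,\ell$. It decreases by at least $1$ every Birkhoff sum of $a$ over an interval containing $[0,\ell)$.

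By Theorem 3.1(ii), the image of $\nu|_{[\beta]}$ under $U$ is $J\nu|_{[\alpha]}$, where
$$J(\omega)=\prod_{j<\ell}\frac{g(\sigma^jU^{-1}\omega)}{g(\sigma^j\omega)}.$$
The product converges at an exponential rate, and $J$ is Hölder on $[\alpha]$. The Hölder function $\Xi=\mathbf 1_{[\beta]}-J\mathbf 1_{[\alpha]}$ satisfies, for every bounded $\Psi$,
$$\int\Xi\,\Psi\,d\nu=\int_{[\beta]}(\Psi-\Psi\circ U)\,d\nu. \tag{5}$$
Taking $\Psi=\Xi\circ\sigma^i$ shows that the correlations of $\Xi$ decay exponentially. Hence $\Xi_j:=\sum_{0\le i\le j-\ell}\Xi\circ\sigma^i$ satisfies $\|\Xi_j\|_{L^2(\nu)}\le C\sqrt j$.

Let $R>0$, let $\Psi_R$ be the truncation of $a_j$ at the levels $\pm(R+1)$, and let $N_j$ count the indices $i\in[0,j-\ell]$ with $\sigma^i\omega\in[\beta]$. Replacing $\beta$ by $\alpha$ at such an index never increases $\Psi_R$. It decreases $\Psi_R$ by at least $1$ if $|a_j|\le R$. By (5) and the invariance of $\nu$,
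$$\int_{\{|a_j|\le R\}}N_j\,d\nu\le\int\Xi_j\Psi_R\,d\nu\le C(R+1)\sqrt j .$$
Since $N_j/j\to\nu([\beta])>0$ in $L^1(\nu)$, we obtain
$$\nu(|a_j|\le R)\le\frac{C(R+1)}{\sqrt j}+o(1)\quad\text{as }j\to+\infty,$$
uniformly in $R$. By Theorem 3.1(i), the average in the statement is at most
$$\frac Cm\sum_{0\le j\le Cm}\nu\big(|a_j|\le\varepsilon\sqrt m+C\big)\le C\varepsilon+o(1).\qquad\square$$

## 4 A Hopf argument with noise

In this section we work on $M=\mathbb T^d$, or on its cover $\mathbb R^d$, and $\nabla$ is the gradient in $x_1,\dots,x_n$. Let $W$ be a Brownian motion in these $n$ variables. Let $\Phi_{s,t}$ be the flow of
$$dX_t=B(X_t)\,dt+\sqrt{2\kappa}\,dW_t,$$
and write $\Phi_t=\Phi_{0,t}$. The function $X_t-\sqrt{2\kappa}W_t$ solves an ordinary differential equation with a translated vector field. Hence, for every path $W$, the maps $\Phi_{s,t}$ are volume-preserving diffeomorphisms. Their first two derivatives are bounded independently of $W$ and $\kappa$ when $t-s\le1$. We take $X_0$ uniform on $M$ and independent of $W$, so that $X$ is stationary.

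Fix $\chi\in(0,1)$ such that the nonzero exponents on $E$ have modulus larger than $3\chi$. Put $a_*=\max(1,\|DB\|_\infty)$, fix an integer $K>8a_*(d+1)/\chi$, and set
$$m=\Big\lfloor\frac{\ln(1/\kappa)}{8a_*}\Big\rfloor,\qquad T=Km .$$
Then $\mathrm e^{-\chi T}\le\kappa^{d+1}$ for small $\kappa$. For $v\in\mathcal C^1(M)$, define
$$I_t=\int_0^tw(X_s)\,ds+v(X_t)-v(X_0),\qquad\mathcal E(v)=\sqrt\kappa\,\|\nabla v\|_1+\sup_{0\le t\le T}\mathbb E|I_t| .$$
Given $W$, the point $X_t$ is uniform. Thus the time reversal of $X$ is the same process with $-B$ in place of $B$, and $\mathcal E(v)$ is unchanged when $(B,w)$ is replaced by $(-B,-w)$.

**Proposition 4.1.** *There is $\eta>0$ such that $\mathcal E(v)\ge\eta\sqrt T$ for all small $\kappa$ and all $v\in\mathcal C^1(M)$.*

### 4.1 Unstable discs along noisy trajectories

Let $\mathbb R^d=E^u\oplus\mathbb RB\oplus E^s$ be the Oseledets splitting on $E$, and let $d_u=\dim E^u$. In case (a), the time component of a tangent vector is preserved by $D\varphi_t$, so $E^u$ and $E^s$ have no time component.

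The Oseledets-Pesin reduction [2] provides measurable invertible matrices $Q(p)$ and a measurable function $\ell\ge1$ with the following properties almost everywhere on $E$.

- The matrix $Q(p)$ maps $\mathbb R^{d_u}\times\{0\}$ onto $E^u(p)$, and $\{0\}\times\mathbb R^{d-d_u}$ onto $\mathbb RB(p)\oplus E^s(p)$.
- We have $\|Q(p)^{\pm1}\|\le\ell(p)$ and $\ell(\varphi_{\pm1}p)\le\mathrm e^{\chi/3}\ell(p)$.
- We have $Q(\varphi_1p)^{-1}D\varphi_1(p)Q(p)=\operatorname{diag}(H^u,H^{cs})$, with $\|(H^u)^{-1}\|\le\mathrm e^{-3\chi}$ and $\|H^{cs}\|\le\mathrm e^{\chi}$.

The same holds for $-B$, with $E^u$ and $E^s$ exchanged. By Lusin's theorem, there is a compact set $\Lambda\subset E$ with $|E\setminus\Lambda|\le|E|/(100K)$ on which, for both $B$ and $-B$, the matrix $Q$ is continuous and $\ell\le L$ for some constant $L$.

**Lemma 4.2.** *Let $\vartheta\in(0,1)$, and let $\varrho>0$ be small enough. For all small $\kappa$, there is an event $\mathcal G$ with $\mathbb P(\mathcal G)\ge0.9|E|$ on which $X_T\in\Lambda$ and a random disc*
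$$\gamma=\big\{X_T+Q(X_T)(y,G(y)):\ y\in\mathbb R^{d_u},\ |y|\le\varrho\big\},\qquad G(0)=0,\quad\|DG\|\le\vartheta,$$
*is defined, such that for all measurable $F\ge0$ on $M$ and all $v\in\mathcal C^1(M)$,*
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\int_\gamma F\Big]\le C\int_MF,\qquad\mathbb E\Big[\mathbf 1_{\mathcal G}\int_\gamma|v-v(X_T)|\Big]\le C(\mathcal E(v)+1). \tag{6}$$

*Proof. Step 1: the event $\mathcal G$.* Put $p_j=X_{jm}$. The event $\sup_{t\le T}|W_t|\le\kappa^{-1/8}$ has probability tending to $1$. On it, Gronwall's lemma gives
$$|X_{jm+t}-\varphi_t(p_j)|\le3\kappa^{1/4}\qquad(0\le t\le m,\ 0\le j<K). \tag{7}$$
Let $\mathcal G$ be the part of this event on which $p_0,\dots,p_K$ and $\varphi_m(p_0),\dots,\varphi_m(p_{K-1})$ all lie in $\Lambda$.

The points $\varphi_m(p_j)$ and $p_{j+1}$ are both uniform on $M$, and their distance tends to $0$ in probability. Approximating $\mathbf 1_E$ in $L^1$ by continuous functions, and using the invariance of $E$, we get $\mathbb P(p_j\in E,\ p_{j+1}\notin E)\to0$. Therefore, for small $\kappa$,
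$$\mathbb P(\mathcal G)\ge|E|-(2K+1)|E\setminus\Lambda|-o(1)\ge0.9|E| .$$

*Step 2: charts.* We work on $\mathcal G$. Set $Q_i=Q(\varphi_{i-jm}(p_j))$ for $jm\le i<(j+1)m$, and $Q_T=Q(X_T)$. Since $\varphi_m(p_j)\in\Lambda$,
$$\|Q_i^{\pm1}\|\le\ell_i:=L\mathrm e^{\chi(T-i)/3},\qquad\text{and also}\qquad\|Q_i^{\pm1}\|\le L\kappa^{-1/24}.$$
The maps
$$F_i(z)=Q_{i+1}^{-1}\big(\Phi_{i,i+1}(X_i+Q_iz)-X_{i+1}\big)$$
fix $0$ and satisfy $\|D^2F_i\|\le C\ell_i^3$.

By (7), $D\Phi_{i,i+1}(X_i)$ differs from $D\varphi_1(\varphi_{i-jm}p_j)$ by $O(\kappa^{1/4})$. Hence $DF_i(0)$ differs from the corresponding matrix $\operatorname{diag}(H^u,H^{cs})$ by $o(1)$, uniformly in $i$ and on $\mathcal G$. When $i+1$ is a multiple of $m$, this uses the uniform continuity of $Q$ on $\Lambda$. Given $\delta>0$, we can therefore fix $\varrho_0>0$ such that, for small $\kappa$,
$$\|DF_i(z)-\operatorname{diag}(H^u,H^{cs})\|\le\delta\quad\text{for }|z|\le2R_i,\qquad R_i:=\varrho_0\mathrm e^{-\chi(T-i)}.$$

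*Step 3: graph transform.* We choose $\delta$ small in terms of $\chi$ and $\vartheta$. Consider the graph of a map $G_i$ on $\{|y|\le R_i\}$, with $G_i(0)=0$ and $\|DG_i\|\le\vartheta$. Let $\psi_i(y)$ be the first component of $F_i(y,G_i(y))$. The map $\psi_i$ expands distances by at least $\mathrm e^{2\chi}$, so its image contains $\{|y|\le R_{i+1}\}$. Over this ball, the image of the graph is the graph of a map $G_{i+1}$ with slope at most
$$\frac{\delta+(\mathrm e^\chi+\delta)\vartheta}{\mathrm e^{3\chi}-2\delta}\le\vartheta .$$
Differentiating twice the relation between $G_i$ and $G_{i+1}$ gives
$$\|D^2G_{i+1}\|\le\mathrm e^{-4\chi}\big(\mathrm e^{2\chi}\|D^2G_i\|+C\ell_i^3\big).$$

We start with a linear $G_0$, corresponding to an affine plane $X_0+P$. By compactness, $P$ can be chosen measurably in a fixed finite family of spaces $E^u(p)$ with $p\in\Lambda$. Then $\|D^2G_i\|\le C\ell_i^3$ for all $i$, and $\ln|\det D\psi_i|$ has Lipschitz constant at most $C\ell_i^3$.

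Let $\gamma_0$ be the disc of radius $\varrho_0$ obtained at time $T$. It lies in $\Phi_T(X_0+P)$. Its preimage at time $i$ has diameter at most $C\mathrm e^{-2\chi(T-i)}$ in the chart. Since $\sum_i\ell_i^3\mathrm e^{-2\chi(T-i)}\le C$, we obtain two facts on $D_0:=\Phi_T^{-1}(\gamma_0)$:

- the Jacobian $J_P$ of $\Phi_T$ along $P$ varies by at most a factor $C$ on $D_0$;
- $|\Phi_t(y)-X_t|\le C\mathrm e^{-\chi(T-t)}$ for $y\in D_0$ and $0\le t\le T$.

We take $\varrho<\varrho_0/(8L^2)$, let $\gamma\subset\gamma_0$ be the disc of radius $\varrho$, and put $D=\Phi_T^{-1}(\gamma)$.

*Step 4: domination by Lebesgue measure.* Fix $W$ and $P$. Let $\Omega\subset\mathbb R^d$ be the periodic set of initial points $x$ for which $\mathcal G$ occurs and $P$ is chosen. We indicate the dependence of the discs on $x$. For $y\in\mathbb R^d$, put
$$\Omega_y=\{x\in\Omega\cap(y+P):\ y\in D(x)\}.$$
Let $x,x'\in\Omega_y$. The connected set $\gamma(x')$ lies in the embedded $d_u$-manifold $\Phi_T(y+P)$, has diameter at most $4L\varrho$, and meets $\gamma(x)$. It cannot reach the boundary of $\gamma_0(x)$, which is at distance at least $\varrho_0/L$ from its center. Thus $\gamma(x')\subset\gamma_0(x)$, and $x'\in D_0(x)$.

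Consequently $\Omega_y\subset D_0(x)$, and the $d_u$-dimensional measure of $\Omega_y$ is at most $C/J_P(y)$. By Fubini's theorem and periodicity,
$$\int_{\Omega/\mathbb Z^d}\int_{\gamma(x)}F\,dx=\int_MF(\Phi_Ty)\,J_P(y)\,\operatorname{vol}_{d_u}(\Omega_y)\,dy\le C\int_MF .$$
Summing over the finitely many $P$ proves the first inequality in (6), even conditionally on $W$.

*Step 5: oscillation of $v$.* Let $Y$ be uniform on $\gamma$, and put $Y_0=\Phi_T^{-1}(Y)$. By Step 4, given $W$, the law of $Y_0$ restricted to $\mathcal G$ has a density at most $C$. Write $I_T(y)$ for the value of $I_T$ with initial point $y$ and the same path $W$. By Step 3, the integrals of $w$ along the trajectories of $Y_0$ and $X_0$ differ by at most $C$. Hence
$$|v(Y)-v(X_T)|\le|I_T(Y_0)|+|I_T(X_0)|+|v(Y_0)-v(X_0)|+C .$$
The first two terms have expectation at most $C\mathcal E(v)$ on $\mathcal G$.

For the third one, note that $|Y_0-X_0|\le C\kappa^{d+1}$ and that $Y_0-X_0\in P$ has no time component. Mollify $v$ at scale $\kappa$ in $x_1,\dots,x_n$. This changes $v$ by at most $C\kappa\|\nabla v\|_1$ in $L^1$. The Lipschitz constant of the mollified function in these variables is at most $C\kappa^{-n}\|\nabla v\|_1$, after averaging over the time slices in case (a). The third term thus has expectation at most $C\kappa\|\nabla v\|_1$ on $\mathcal G$. This proves (6). $\square$

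### 4.2 A large set on which $v$ is almost constant

**Lemma 4.3.** *For all small $\kappa$ and all $v\in\mathcal C^1(M)$, there is a set $Z\subset E$ with $|Z|\ge1/C$ on which the oscillation of $v$ is at most $C(\mathcal E(v)+1)$.*

*Proof.* We first claim that
$$\|v\circ\varphi_t-v\|_1\le C(\mathcal E(v)+1)\qquad\text{for }|t|\le1. \tag{8}$$
It is enough to treat $t\ge0$. For $a\in[0,1]$, let $X^a$ be the solution driven by $aW$ and starting at $X_0$. Given $W$, each $X^a_t$ is uniform. Moreover, $\partial_aX_t^a$ has no time component and has norm at most $C\sqrt\kappa\sup_{[0,1]}|W|$. Integration in $a$ gives
$$\mathbb E|v(X_t)-v(\varphi_tX_0)|\le C\sqrt\kappa\,\|\nabla v\|_1 .$$
Since $\mathbb E|v(X_t)-v(X_0)|\le\mathcal E(v)+\|w\|_\infty$, the claim follows.

Apply Lemma 4.2 to $B$ and to $-B$, with independent data. We get discs $\gamma^u$ and $\gamma^s$, centered at points $p$ and $q$ of $\Lambda$, on events $\mathcal G$ and $\mathcal G'$. Put
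$$\gamma^{cs}=\bigcup_{|t|\le\varrho}\varphi_t(\gamma^s).$$
The spaces $E^u$, $\mathbb RB$ and $E^s$ are continuous and uniformly transverse on $\Lambda$. If $\vartheta$ and then $\varrho$ are small, $\gamma^{cs}$ is a nearly flat disc of dimension $d-d_u$. By (8) and the invariance of the measure, it satisfies both inequalities in (6), with center $q$.

Partition $\Lambda$ into finitely many pieces of diameter much smaller than $\varrho$. When $p$ and $q$ lie in the same piece, $\gamma^u$ and $\gamma^{cs}$ meet at a unique point $z$, at distance at least $1/C$ from their boundaries. The laws of $p$ on $\mathcal G$ and of $q$ on $\mathcal G'$ are both dominated by Lebesgue measure on $\Lambda$, and have mass at least $0.9|E|$. Hence there is a piece $\Lambda_1$ for which both events
$$\mathcal G_1=\mathcal G\cap\{p\in\Lambda_1\},\qquad\mathcal G_1'=\mathcal G'\cap\{q\in\Lambda_1\}$$
have probability at least $1/C$.

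Fix $\gamma^u$. If $z$ lies in a given small ball of radius $\varepsilon$, then $\gamma^{cs}$ has volume at least $\varepsilon^{d-d_u}/C$ in the doubled ball. By (6), the expectation of this volume is at most $C\varepsilon^d$. So $z$ lies in the given ball with probability at most $C\varepsilon^{d_u}$. It follows that the conditional law of $z$ on $\mathcal G_1'$ is dominated by $C$ times the volume of $\gamma^u$. The same argument applies with the two discs exchanged. The second inequality in (6) now yields
$$\mathbb E\big[\mathbf 1_{\mathcal G_1\cap\mathcal G_1'}\big(|v(p)-v(z)|+|v(z)-v(q)|\big)\big]\le C(\mathcal E(v)+1).$$
By independence, some value $v_0$ of $v(q)$ satisfies $\mathbb E[\mathbf 1_{\mathcal G_1}|v(p)-v_0|]\le C(\mathcal E(v)+1)$. The law of $p$ is dominated by Lebesgue measure, so Markov's inequality completes the proof. $\square$

### 4.3 Proof of Proposition 4.1

Let $Z$ be given by Lemma 4.3. By stationarity and the Cauchy-Schwarz inequality,
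$$(m|Z|)^2\le\mathbb E\Big(\int_0^m\mathbf 1_Z(X_t)\,dt\Big)^2\le2m\int_0^m\mathbb P(X_0\in Z,\ X_t\in Z)\,dt .$$
If $X_0,X_t\in Z$ and (7) holds, then for small $\kappa$ and $t\le m$,
$$|S_t(X_0)|\le|I_t|+C(\mathcal E(v)+1).$$
By Markov's inequality for $I_t$, there is a constant $C_1$ such that, for small $\kappa$,
$$\frac1m\int_0^m\big|\{p\in E:\ |S_t(p)|\le C_1(\mathcal E(v)+1)\}\big|\,dt\ge\frac1{C_1}.$$
Lemma 3.2 gives $\varepsilon>0$, depending only on $C_1$ and the flow, such that $C_1(\mathcal E(v)+1)\ge\varepsilon\sqrt m$ for small $\kappa$. Since $T=Km\to+\infty$, the proposition follows. $\square$

## 5 Lower bounds on the diffusivity and the speeds: proofs of Theorems 2.1 and 2.2

*Proof of Theorem 2.1.* Let $v$ be a function on $M$, of class $\mathcal C^2$ in space and $\mathcal C^1$ in time. By Itô's formula,
$$I_t=\int_0^t(w+L_\kappa v)(X_s)\,ds+\sqrt{2\kappa}\int_0^t\nabla v(X_s)\cdot dW_s .$$
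Stationarity gives
$$\mathcal E(v)\le(1+\sqrt{2T})\sqrt\kappa\,\|\nabla v\|_2+T\|w+L_\kappa v\|_1 .$$
By Proposition 4.1, for small $\kappa$,
$$2\sqrt\kappa\,\|\nabla v\|_2+\sqrt T\,\|w+L_\kappa v\|_1\ge\eta. \tag{9}$$
This remains true if $v$ also depends periodically on $x_{n+1},\dots,x_N$, because averaging over these variables does not increase either norm. Taking $v=v_\kappa$ proves item (i) with $D_*=\eta^2/4$.

For item (ii), let $\kappa=1/A$ and $\lambda>0$. Write the principal eigenfunction of (3) as $\psi=\mathrm e^{\lambda v}$, and put $c=k_\lambda/\lambda$. Then
$$A(w+L_\kappa v)+\lambda|e+\nabla v|^2+\frac r\lambda=c. \tag{10}$$
Integration gives
$$c=\frac{\overline r}\lambda+\lambda\int|e+\nabla v|^2\ge2\sqrt{\overline r}\,\|\nabla v\|_2 .$$
Both terms of the middle sum are at most $c$. Hence (10) also yields
$$\|w+L_\kappa v\|_1\le\kappa c\,\big(2+\|r\|_1/\overline r\big).$$
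Inserting these bounds in (9), we obtain
$$\frac c{\sqrt A}\Big(\frac1{\sqrt{\overline r}}+\sqrt{\kappa T}\,\Big(2+\frac{\|r\|_1}{\overline r}\Big)\Big)\ge\eta .$$
This holds for every $\lambda>0$, and $\kappa T\to0$. Formula (4) completes the proof. $\square$

*Proof of Theorem 2.2.* Let $u$ be a pulsating front. In the variables $(t-e\cdot x/c,\,x)$, it is periodic in $x$. Integrate the equation against $1$ and against $u$ over $\mathbb R\times[0,1]^3$ in these variables. Since $w$ has zero mean, and $\nabla u\to0$ at both ends by parabolic estimates, we get the classical identities
$$\iint f(u)=1,\qquad\iint|\nabla u|^2=\iint uf(u)-\frac12\le\frac12 .$$

Choose a smooth nondecreasing function $g$, with $g(0)=0$ and $g(1)=1$, whose derivative is supported in $\{f>0\}$. Then $(g')^2\le Cf$. Define
$$h(x)=-c\int_{\mathbb R}\big(g(u(t,x))-\mathbf 1_{t>0}\big)\,dt .$$
The function $v=h-e\cdot x$ is periodic and of class $\mathcal C^1$. The Cauchy-Schwarz inequality gives $\|\nabla h\|_1\le Cc$.

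Let $Y$ be the diffusion with generator $\Delta-Ab\cdot\nabla$, started uniformly in the cell. For $0\le\tau\le1$, put
$$\delta(t)=u(t,Y_\tau)-u(t+\tau,Y_0).$$
Apply Itô's formula to $s\mapsto u(t+\tau-s,Y_s)$, whose drift is $-f(u)$. This gives
$$\mathbb E\int_{\mathbb R}\delta(t)^2dt\le4\tau\iint|\nabla u|^2+2\tau^2\iint f(u)^2\le C\tau .$$
By Taylor's formula for $g$,
$$|h(Y_\tau)-h(Y_0)|\le c\tau+c\int_{\mathbb R}\Big(g'(u(t+\tau,Y_0))\,|\delta(t)|+C\delta(t)^2\Big)dt .$$
Therefore $\mathbb E|h(Y_\tau)-h(Y_0)|\le Cc\sqrt\tau$.

With $\kappa=1/A$, the process $t\mapsto Y_{\kappa t}$ is the process of Section 4 for $-B$. Its increments of $h$ differ from the corresponding $I_t$ by $\sqrt{2\kappa}\,e\cdot W_t$. Hence $\mathcal E(v)\le C(c+1)\sqrt{\kappa T}$, and Proposition 4.1 gives $c+1\ge\sqrt A/C$. $\square$

## 6 A flow for which the square-root law is exact: proof of Theorem 2.3

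### 6.1 Construction of the flow

We use the stochastic island described by Berger and Turaev [9], which goes back to work of Przytycki.

The matrix $\begin{pmatrix}13&8\\8&5\end{pmatrix}$ acts on $\mathbb T^2$ with sixteen fixed points, including the four points of $(\frac12\mathbb Z)^2/\mathbb Z^2$. In orthonormal eigencoordinates it reads $(\xi,\zeta)\mapsto(\mu\xi,\mu^{-1}\zeta)$, with $\mu>1$. Remove these four points and take the quotient by $\pm\mathrm{Id}$. The result is a sphere with four punctures, which we call $V$.

Near each puncture, write $(\xi,\zeta)=\sqrt{2\rho}\,(\cos\theta,\sin\theta)$ with $\theta\in\mathbb R/\pi\mathbb Z$. The area form is $d\rho\wedge d\theta$, and the map is the time-one map of the Hamiltonian $(\ln\mu)\,\rho\sin2\theta$. Glue in a disc $\{-1\le\rho\le0\}$, and extend the Hamiltonian by the same formula, cut off near the center $\rho=-1$. We obtain a smooth area-preserving diffeomorphism $F$ of a sphere, equal to the identity near the four centers.

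Remove a small neighborhood of one center, rescale the area, and embed the remaining disc in $\mathbb T^2$ in an area-preserving way. Extend $F$ by the identity. By the theorems of Smale and Moser, a compactly supported area-preserving diffeomorphism of a disc is generated by a smooth compactly supported Hamiltonian isotopy. Thus $F$ is the period map of a smooth divergence-free field $q(t,y)$ on $\mathbb T^2$, which we take to vanish for $t\in[0,1/2]$.

Choose $g_2\in\mathcal C_c^\infty(V)$ such that $g:=\partial_\xi^2g_2$ is nonzero at a fixed point of $F$ in $V$. Choose $\beta\in\mathcal C_c^\infty(0,1/2)$ with integral $1$, extended periodically, and set
$$b(t,y,x_3)=\big(q(t,y),\ \beta(t)g(y)\big).$$
This flow satisfies (a) with $n=2$, and $w=\beta g$ has zero mean.

By recurrence, the exponents of $F$ are $\pm\ln\mu$ almost everywhere on $V$. The function $g$ is not a coboundary, since it is nonzero at a fixed point. Its Birkhoff sums under the linear automorphism therefore satisfy a nondegenerate central limit theorem [12]. Hence (2) holds, and Theorem 2.1 gives both lower bounds in Theorem 2.3.

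### 6.2 An approximate corrector

**Lemma 6.1.** *For small $\kappa$, there is $v_0\in\mathcal C^\infty(\mathbb T^2)$ such that $|\nabla v_0|\le C\kappa^{-1/2}$ and such that $R:=g+v_0\circ F-v_0$ satisfies*
$$\Big|\int R\,\Theta\Big|\le C\sqrt\kappa\,\|\nabla\Theta\|_1\qquad\text{for all }\Theta\in\mathcal C^1(\mathbb T^2).$$

*Proof.* Norms and gradients refer to the flat metric of the torus containing $V$. The coordinates $(\rho,\theta)$ are smooth up to $\partial V$. We extend $\rho$ to a smooth positive function on $V$. The forms $d\xi,d\zeta$ are defined up to a common sign, which cancels in all formulas below.

Near $\partial V$ we have $d\xi=(2\rho)^{-1/2}\cos\theta\,d\rho-(2\rho)^{1/2}\sin\theta\,d\theta$. It follows that, on $V$,
$$\frac{\sqrt\rho}C\le|d\xi|,\qquad|d\xi|+|d\zeta|\le\frac C{\sqrt\rho},\qquad|\nabla^jd\xi|\le C_j\frac{|d\xi|}{\rho^j},$$
and that $|d\xi|\ge|\xi|/(C\rho)$ near $\partial V$. Moreover $\rho\circ F\asymp\rho$ and $|d\xi|\circ F\asymp|d\xi|$.

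A point close to a puncture can be sent by $F^i$ into the support of $g_2$ only if $\mu^i|\xi|\ge1/C$. Therefore
$$\mu^i|d\xi|\ge\frac1{C\rho}\qquad\text{on the support of }g_2\circ F^i,\quad i\ge0. \tag{11}$$

Let $\phi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,+\infty)$. Define
$$v_0=\sum_{i\ge0}\phi\big(\sqrt\kappa\,\mu^i|d\xi|\big)\,g\circ F^i .$$
By (11), this is a finite sum supported in $\{\rho\ge\sqrt\kappa/C\}$. The gradient of its $i$-th term is at most
$$C\big(\rho^{-1}+\mu^i|d\xi|+\mu^{-i}|d\zeta|\big)\le C\mu^i|d\xi| .$$
Only indices with $\mu^i|d\xi|\le2\kappa^{-1/2}$ contribute, so $|\nabla v_0|\le C\kappa^{-1/2}$.

For small $\kappa$, the term $i=0$ equals $g$. Hence $R=\sum_{i\ge1}a_i\,g\circ F^i$, where
$$a_i=\phi\big(\sqrt\kappa\,\mu^{i-1}|d\xi|\circ F\big)-\phi\big(\sqrt\kappa\,\mu^i|d\xi|\big).$$
The function $a_i$ is supported where $\mu^{-i}\asymp\sqrt\kappa\,|d\xi|$, and $|\nabla^ja_i|\le C_j\rho^{-j}$. In particular, the supports have bounded overlap.

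Put $\Upsilon=\nabla\xi/|d\xi|^2$, $g_1=\partial_\xi g_2$ and $g_0=g$. For $j=0,1$,
$$\Upsilon\cdot\nabla(g_{j+1}\circ F^i)=\mu^ig_j\circ F^i+O\big(\mu^{-i}|d\zeta|/|d\xi|\big).$$
Thus, for any amplitude $a$ supported in the support of $a_i$,
$$a\,g_j\circ F^i=\operatorname{div}\big(\mu^{-i}a\,(g_{j+1}\circ F^i)\,\Upsilon\big)-\mu^{-i}\operatorname{div}(a\Upsilon)\,g_{j+1}\circ F^i+O\big(|a|\,\kappa/\rho\big).$$
On that support, $\mu^{-i}|\nabla^l\Upsilon|\le C_l\sqrt\kappa\,\rho^{-l}$. Apply the identity with $j=0$ and $a=a_i$, and then with $j=1$ and $a=-\mu^{-i}\operatorname{div}(a_i\Upsilon)$. By (11), all terms are supported in $\{\rho\ge\sqrt\kappa/C\}$. Summing over $i$, we get
$$R=\operatorname{div}G+R',\qquad|G|\le C\sqrt\kappa,\qquad|R'|\le\frac{C\kappa}{\rho^2}\,\mathbf 1_{\{\rho\ge\sqrt\kappa/C\}} .$$

Since $\int R=0$, we may assume that $\int\Theta=0$. The Poincaré and trace inequalities then bound by $C\|\nabla\Theta\|_1$ the integrals of $|\Theta|$ over $\mathbb T^2$ and over each curve $\{\rho=\text{const}\}$ near $\partial V$. As $\int_{\sqrt\kappa/C}^\infty\kappa\rho^{-2}d\rho=C\sqrt\kappa$, the lemma follows. $\square$

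### 6.3 The upper bounds

For $s\in[0,1/2]$, set
$$v(s,\cdot)=v_0+\Big(\int_0^s\beta\Big)(v_0\circ F-v_0).$$
For $s\in[1/2,1]$, transport $v$ by the flow of $q$. Then $v(1,\cdot)=v_0$, so $v$ is periodic. The function $h=x_3+v$ satisfies
$$(\partial_s+b\cdot\nabla)h=\beta R,\qquad|\nabla h|\le C\kappa^{-1/2}.$$
We conclude by energy estimates, in the spirit of the variational principles of [18].

Let $h_\kappa=x_3+v_\kappa$, so that $L_\kappa h_\kappa=0$. Testing this equation with $h_\kappa-h$ and using Lemma 6.1 gives
$$D_\kappa=\kappa\int\nabla h\cdot\nabla h_\kappa+\int\beta R\,(h_\kappa-h)\le C\sqrt{D_\kappa}+C .$$
Hence $D_\kappa\le C$.

Now let $\kappa=1/A$, and write the principal eigenfunction of (3) as $\psi=\mathrm e^{\lambda v}\widetilde\psi$, with $\|\widetilde\psi\|_2=1$. Testing its equation with $\mathrm e^{-\lambda v}\widetilde\psi$ gives
$$k_\lambda=-\int|\nabla\widetilde\psi|^2+\int\big(\lambda^2|\nabla h|^2+\lambda A\beta R+r\big)\widetilde\psi^2 .$$
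By Lemma 6.1 with $\Theta=\widetilde\psi^2$, the term containing $R$ is at most
$$C\lambda\sqrt A\,\|\nabla\widetilde\psi\|_2\le\|\nabla\widetilde\psi\|_2^2+CA\lambda^2 .$$
Therefore $k_\lambda\le\max r+CA\lambda^2$. By (4), $c_e[r;Ab]\le C\sqrt{A\max r}$. This completes the proof of Theorem 2.3. $\square$

## Appendix A A lattice of blinking vortices: proof of Proposition 2.4

We adapt the linked twist maps of Burton and Easton [13], together with their proof of ergodicity.

**The flow.** Let $\Gamma$ be the boundary of $[-0.4,0.4]^2$, with slightly rounded corners, and let $\ell$ be its length. The curves $\Gamma+\mathbb Z^2$ and $\Gamma+(\frac12,\frac12)+\mathbb Z^2$ cross at right angles in their straight parts, and their union is connected. Thicken them into two families of thin annuli. On each annulus, take positively oriented area-preserving coordinates $(s,z)\in\mathbb R/\ell\mathbb Z\times[-\delta,\delta]$ that are Euclidean near the crossings. The crossings are then squares. Let $\mathcal N$ be the union of the open annuli.

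Let $a$ increase smoothly from $0$ to $2\ell$ on $[-\delta,\delta]$, with $a'>0$ inside and all derivatives vanishing at the ends. Let $F_1$ act by $s\mapsto s+a(z)$ on the first family, and let $F_2$ act by $s\mapsto s-a(z)$ on the second. Extend both by the identity. Each is a product of area-preserving diffeomorphisms supported in disjoint discs. As in Section 6.1, $F=F_2\circ F_1$ is therefore the period map of a smooth flow $b$ with periodic stream function, and so with zero mean.

**Hyperbolicity.** The cones $\{ds\,dz\ge0\}$ on the first family and $\{ds\,dz\le0\}$ on the second agree on the squares. They are preserved by $DF_1$ and $DF_2$, which do not decrease the norm $|ds|+|dz|$ on them. The same holds for the complementary closed cones and the inverse maps.

The map $DF$ sends the cone strictly inside itself when $F_1(x)$ lies in an open square. This happens along almost every orbit in $\mathcal N$, since otherwise the orbit is that of a rational rotation of a circle $\{z=\text{const}\}$. By Wojtkowski's criterion [32], the exponents are nonzero almost everywhere on $\mathcal N$. By the monotonicity of the norm, unstable curves are tangent to the interior of the cones, and stable curves to the interior of the complementary cones.

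**Intersections.** By absolute continuity and Fatou's lemma, the iterates of almost every local unstable curve have lengths tending to infinity. Such a curve is monotone in both coordinates. When it is long, it either crosses an annulus of the first family from one boundary to the other, or winds twice around one. In both cases its image under $F_1$ runs through every square of that annulus. The image under $F_2$ then runs through every square of the adjacent annuli, and so on.

Thus, for any square in the plane, all large iterates of the curve cross it along the second family. Likewise, all large backward iterates of almost every local stable curve cross it along the first family. These two curves meet transversally.

**Conclusion.** Let $h$ be a measurable $F$-invariant function on $\mathcal N\subset\mathbb R^2$ that is the sum of a linear function and a periodic one. By Lusin's theorem and the ergodic theorem, outside a null set, $h$ is constant along stable and unstable curves. The transverse intersections above and the absolute continuity of these laminations [2] show, by Hopf's argument, that $h$ is constant almost everywhere.

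Taking $h$ periodic shows that $F$ is ergodic on $\mathcal N/\mathbb Z^2$. Since $b$ has zero mean and $F$ is the identity outside $\mathcal N$, it follows that $S_t/t\to0$ almost everywhere.

If the displacement in a direction $e$ were tight on $\mathcal N/\mathbb Z^2$, it would be a measurable coboundary [30]. Some function $h=e\cdot x+v$, with $v$ periodic, would then be invariant, hence constant. This is impossible, so (2) holds. $\square$

## References

[1] B. Audoly, H. Berestycki, Y. Pomeau, Réaction diffusion en écoulement stationnaire rapide, *C. R. Acad. Sci. Paris Sér. IIb* 328 (2000).

[2] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

[3] S. Ben Ovadia, Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds, *J. Mod. Dyn.* 13 (2018).

[4] S. Ben Ovadia, Hyperbolic SRB measures and the leaf condition, *Comm. Math. Phys.* 387 (2021).

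[5] A. Bensoussan, J.-L. Lions, G. Papanicolaou, *Asymptotic Analysis for Periodic Structures*, North-Holland, 1978 (background on effective diffusivities).

[6] H. Berestycki, F. Hamel, Front propagation in periodic excitable media, *Comm. Pure Appl. Math.* 55 (2002).

[7] H. Berestycki, F. Hamel, G. Nadin, Asymptotic spreading in heterogeneous diffusive excitable media, *J. Funct. Anal.* 255 (2008).

[8] H. Berestycki, F. Hamel, N. Nadirashvili, Elliptic eigenvalue problems with large drift and applications to nonlinear propagation phenomena, *Comm. Math. Phys.* 253 (2005).

[9] P. Berger, D. Turaev, On Herman's positive entropy conjecture, *Adv. Math.* 349 (2019).

[10] L. Biferale, A. Crisanti, M. Vergassola, A. Vulpiani, Eddy diffusivities in scalar transport, *Phys. Fluids* 7 (1995).

[11] N. Boutillon, F. Hamel, L. Roques, Periodic KPP equations: new insights into persistence, spreading, and the role of advection, arXiv:2503.20390.

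[12] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470, 1975.

[13] R. Burton, R. Easton, Ergodicity of linked twist maps, in *Global Theory of Dynamical Systems*, Lecture Notes in Math. 819, 1980.

[14] J. Buzzi, O. Sarig, Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps, *Ergodic Theory Dynam. Systems* 23 (2003).

[15] W. Cooperman, G. Iyer, J. Nolen, Residual diffusivity for expanding Bernoulli maps, preprint, 2025.

[16] G. Damköhler, Der Einfluss der Turbulenz auf die Flammengeschwindigkeit in Gasgemischen, *Z. Elektrochem.* 46 (1940).

[17] S. Dyatlov, M. Zworski, Stochastic stability of Pollicott-Ruelle resonances, *Nonlinearity* 28 (2015).

[18] A. Fannjiang, G. Papanicolaou, Convection enhanced diffusion for periodic flows, *SIAM J. Appl. Math.* 54 (1994).

[19] G. Iyer, J. Nolen, Residual diffusivity for noisy Bernoulli maps, preprint, 2024.

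[20] H. Kesten, On the number of self-avoiding walks, *J. Math. Phys.* 4 (1963).

[21] F. Ledrappier, Y. Lima, O. Sarig, Ergodic properties of equilibrium measures for smooth three dimensional flows, *Comment. Math. Helv.* 91 (2016).

[22] Y. Lima, O. Sarig, Symbolic dynamics for three-dimensional flows with positive topological entropy, *J. Eur. Math. Soc.* 21 (2019).

[23] J. Lyu, Z. Wang, J. Xin, Z. Zhang, A convergent interacting particle method and computation of KPP front speeds in chaotic flows, *SIAM J. Numer. Anal.* 60 (2022).

[24] J. Lyu, J. Xin, Y. Yu, Computing residual diffusivity by adaptive basis learning via spectral method, *Numer. Math. Theory Methods Appl.* 10 (2017).

[25] A. Novikov, L. Ryzhik, Boundary layers and KPP fronts in a cellular flow, *Arch. Ration. Mech. Anal.* 184 (2007).

[26] Ya. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, *Russian Math. Surveys* 32 (1977).

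[27] L. Ryzhik, A. Zlatoš, KPP pulsating front speed-up by flows, *Commun. Math. Sci.* 5 (2007).

[28] O. Sarig, Symbolic dynamics for surface diffeomorphisms with positive entropy, *J. Amer. Math. Soc.* 26 (2013).

[29] O. Sarig, Bernoulli equilibrium states for surface diffeomorphisms, *J. Mod. Dyn.* 5 (2011).

[30] K. Schmidt, *Cocycles on Ergodic Transformation Groups*, Macmillan India, 1977.

[31] H. F. Weinberger, On spreading speeds and traveling waves for growth and migration models in a periodic habitat, *J. Math. Biol.* 45 (2002).

[32] M. Wojtkowski, Invariant families of cones and Lyapunov exponents, *Ergodic Theory Dynam. Systems* 5 (1985).

[33] A. Zlatoš, Sharp asymptotics for KPP pulsating front speed-up and diffusion enhancement by flows, *Arch. Ration. Mech. Anal.* 195 (2010).

[34] A. Zlatoš, Reaction-diffusion front speed enhancement by flows, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 28 (2011).
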